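# The fractional Calderón problem with boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global uniqueness in the fractional Calderón problem when both the sources and the measurements lie on the boundary of the domain. Let $0<s<1$, and let $\Omega\subset\mathbb R^n$, $n\ge2$, be any polyhedron or a generic smooth domain. Then the boundary Dirichlet-to-Neumann map between two arbitrary boundary patches determines every compactly supported potential. One measurement suffices for continuous potentials. We also recover general perturbations and Riemannian metrics, and treat all non-integer $s>0$ on domains with an edge or a nowhere analytic boundary patch. The results follow from a new unique continuation theorem for boundary Cauchy data, which is false in the ball.

## 1. Introduction

### 1.1 Previous results

Ghosh, Salo and Uhlmann [GSU] showed that the potential in $((-\Delta)^s+q)u=0$ in $\Omega$ is determined by sources and measurements in two open subsets of $\mathbb R^n\setminus\overline\Omega$. Covi, Mönkkönen, Railo and Uhlmann [CMRU] extended this to all non-integer $s>0$ and differential perturbations of order less than $2s$. Other results cover a single measurement [GRSU], observation at one point [HL], Riemannian metrics [FGKRSU], a metric together with a potential [FKU], and bounded conductivities [UZ].

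All of these use sources or measurements on an open set of full dimension. The reason is their common tool, *antilocality* [GSU, CMR]: if $u\in H^r(\mathbb R^n)$ for some $r\in\mathbb R$, and $u=(-\Delta)^su=0$ on a nonempty open set, then $u=0$.

Calderón's original question concerns measurements on $\partial\Omega$, and the fractional Laplacian has such measurements too. For $0<s<1$ and smooth $\Omega$, one can solve
$$(-\Delta)^su=0\ \text{ in }\Omega,\qquad u=0\ \text{ outside }\overline\Omega,\qquad u/d^{s-1}=f\ \text{ on }\partial\Omega,$$
where $d$ is the distance to $\partial\Omega$ [Ab, G1]. The map sending $f$ to the normal derivative of $u/d^{s-1}$ is Grubb's Dirichlet-to-Neumann operator [G2].

Little is known about the corresponding inverse problem. Ghosh [Gh] recovered a potential from boundary measurements, but with sources in an exterior open set. He also studied the unperturbed boundary problem in a ball. Gimperlein and Goffeng [GG] obtained the first determination result with both sources and measurements on the boundary. For $(-\Delta+V)^s$ they recover the Taylor series of $V$ at $\partial\Omega$, and hence real-analytic $V$. To my knowledge, no global uniqueness theorem for non-analytic coefficients was known from these data, on any domain.

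### 1.2 Setting

Throughout, $n\ge2$ and $s=k+\sigma$, where $k\ge0$ is an integer and $0<\sigma<1$. We write $L=(-\Delta)^s$. The domain $\Omega$ is bounded and Lipschitz. The closure $\widetilde H^s(\Omega)$ of $C_c^\infty(\Omega)$ in $H^s(\mathbb R^n)$ therefore consists of the elements supported in $\overline\Omega$. Pairings are bilinear.

Let $\Sigma$ be the set of points near which $\partial\Omega$ is $C^\infty$. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and let $d_\pm=\max(\pm d,0)$. If $w=d_+^sb$ near a point of $\Sigma$, with $b$ smooth, set
$$\gamma w=(b,\partial_db,\dots,\partial_d^kb)|_\Sigma .$$
For $s<1$ this is the single trace $w/d^s$.

Fix a compact set $K\subset\overline\Omega$. A *perturbation supported in $K$* is a bounded linear map $P:H^s(\mathbb R^n)\to H^{-s}(\mathbb R^n)$ such that

- $\langle Pu,v\rangle=0$ whenever $u$ or $v$ vanishes near $K$;
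- $L+P:\widetilde H^s(\Omega)\to\widetilde H^s(\Omega)^*$ is invertible.

This includes every operator of [CMRU] whose coefficients are supported in $K$, under the usual assumption that $0$ is not a Dirichlet eigenvalue. Nonlocal $P$ are also allowed.

Let $G_P^tF\in\widetilde H^s(\Omega)$ denote the solution of $(L+P^t)w=F$ in $\Omega$. For $f\in C_c^\infty(\Sigma\setminus K)^{k+1}$, the solution $u_f=u_f^P$ with boundary datum $f$ is defined by transposition:
$$\langle u_f,F\rangle=\int_\Sigma f\cdot\gamma(G_P^tF)\,dS,\qquad F\in C_c^\infty(\mathbb R^n).\tag{1}$$
It is supported in $\overline\Omega$ and solves $(L+P)u_f=0$ in $\Omega$ (Lemma 7). Our data are
$$\Lambda_Pf=\gamma u_f\quad\text{on }\Sigma\setminus(K\cup\operatorname{supp}f).$$
For $s<1$, Lemma 7 also gives $u_f/d^{s-1}=c_sf$ with $c_s>0$. Thus $\Lambda_Pf$ is, up to a constant, Grubb's Neumann trace, observed only away from $\operatorname{supp}f$.

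For $\theta\in(0,2\pi)\setminus\{\pi\}$, define the wedge
$$\mathcal W_\theta=\{(\rho\cos\varphi,\rho\sin\varphi,x''):\rho>0,\ |\varphi|<\theta/2,\ x''\in\mathbb R^{n-2}\}.$$
A point $x_0\in\partial\Omega$ is an *edge point* if a smooth local diffeomorphism takes $x_0$ to $0$ and $\Omega$ to some $\mathcal W_\theta$. In the plane, this is a corner with possibly curved sides. A *polyhedron* is a bounded Lipschitz domain whose closure is a finite union of simplices.

**Definition.** A nonempty relatively open set $\Gamma\subset\partial\Omega\setminus K$ is *admissible* if at least one of the following holds.

- **(a)** $0<s<1$, $\Omega$ is a polyhedron, and $K\subset\Omega$.
- **(b)** $\Gamma$ contains an edge point.
- **(c)** $\Gamma$ contains a nonempty open subset of $\Sigma$ that is nowhere real analytic.

In case (a), every patch is admissible. By the usual Baire argument, a generic $C^\infty$ boundary is nowhere analytic, and then every patch outside $K$ satisfies (c).

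### 1.3 New results

**Theorem 1.** Let $P_1,P_2$ be perturbations supported in $K$, and let $\Gamma_1,\Gamma_2$ be admissible. Suppose that
$$\Lambda_{P_1}f=\Lambda_{P_2}f\ \text{ on }(\Gamma_2\cap\Sigma)\setminus\operatorname{supp}f\qquad\text{for all }f\in C_c^\infty(\Gamma_1\cap\Sigma)^{k+1}.\tag{2}$$
Then $P_1\psi=P_2\psi$ in $\Omega$ for all $\psi\in C_c^\infty(\Omega)$. In particular, if the $P_j$ are differential operators, their coefficients agree in $\Omega$.

The two exterior open sets of [GSU, CMRU] are thus replaced by two boundary patches, which may be small and disjoint.

**Theorem 2 (one measurement).** Let $q_1,q_2\in C(\overline\Omega)$ define perturbations supported in $K$. Let $0\ne f\in C_c^\infty(\Sigma\setminus K)^{k+1}$, and let $\Gamma$ be admissible and disjoint from $\operatorname{supp}f$. If $\Lambda_{q_1}f=\Lambda_{q_2}f$ on $\Gamma\cap\Sigma$, then $q_1=q_2$.

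For $s<1$, one function of $n-1$ variables therefore determines a function of $n$ variables.

Next let $g$ be a smooth metric on $\mathbb R^n$, Euclidean outside $K\subset\Omega$. Define $u_f^g$ and $\Lambda_g$ as above, with $(-\Delta_g)^s$ in place of $L+P$ and with the pairing given by $dV_g$.

**Theorem 3 (metrics).** Let $0<s<1$, and assume that $\mathbb R^n\setminus\overline\Omega$ is connected. Let $g_1,g_2$ be two such metrics. If $\Lambda_{g_1}$ and $\Lambda_{g_2}$ agree in the sense of (2), for admissible $\Gamma_1,\Gamma_2$, then $g_1$ is the pullback of $g_2$ by a diffeomorphism that is the identity outside $\Omega$.

The key result is a boundary substitute for antilocality.

**Theorem 4 (unique continuation).** Let $\Gamma$ be admissible. If $w\in\widetilde H^s(\Omega)$ satisfies $Lw=0$ in $\Omega\setminus K$ and $\gamma w=0$ on $\Gamma\cap\Sigma$, then $w=0$.

No equation is imposed on $K$. Strong unique continuation theorems at the boundary, such as [DFV], assume vanishing to infinite order. For $s<1$, Theorem 4 assumes only $w=o(d^s)$. Some geometric hypothesis is necessary:

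**Proposition 5.** If $\Omega$ is a ball and $0<s<1$, the conclusions of Theorems 2 and 4 fail, even with $K\subset\Omega$ and observation on the whole boundary.

Two questions remain open here. We do not decide Theorem 1 for real-analytic boundaries, including the ball. We also require the perturbation to vanish near the patches, and in case (a) near $\partial\Omega$.

### 1.4 Method

In the Caffarelli–Silvestre extension, $\partial\Omega$ has codimension two, so uniqueness in the Cauchy problem does not apply. At an edge we use instead a spectral fact: the angular operator of the extended problem has simple spectrum for every angle $\theta\ne\pi$ (Theorem 9). A moment argument then separates all angular modes from a single trace. In case (c), we differentiate a hypothetical solution until it solves a thin obstacle problem, whose regular free boundary is analytic by [KRS].

That corners and non-analytic boundaries obstruct overdetermined problems is familiar from non-scattering theory [BPS, CV, SS]. The coordinates of Section 3 are classical in diffraction theory [KL]. The monodromy argument adapts Poincaré's idea that monodromy determines accessory parameters. Moment arguments were used for fractional inverse problems in [FGKU].

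## 2. Preliminaries

### 2.1 Boundary regularity and the direct problem

**Lemma 6.** Let $B$ be open, with $B\cap\partial\Omega\subset\Sigma$. Suppose that $w\in H^s(\mathbb R^n)$ vanishes in $B\setminus\Omega$, and that $Lw=F$ in $B\cap\Omega$ with $F\in C^\infty(B)$. Then $w\in d_+^sC^\infty$ near $B\cap\Sigma$. Moreover, $\gamma w\in C^\infty(B\cap\Sigma)^{k+1}$ depends continuously on $(w,F)\in H^s\times C^\infty(B)$.

*Proof.* After shrinking $B$, we have $\Omega\cap B=D\cap B$ for a smooth bounded domain $D$. Grubb's transmission spaces $H^{s(t)}(\overline D)$, $t\ge s$, have the following properties [G1, §4].

- $H^{s(s)}=\widetilde H^s(D)$, and $\bigcap_tH^{s(t)}$ consists of the functions that are smooth in $D$ and of class $d_+^sC^\infty$ near $\partial D$.
- A classical pseudodifferential operator of order $m$ and type $s$, followed by restriction to $D$, maps $H^{s(t)}$ to $H^{t-m}(D)$.
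- If $v\in\widetilde H^s(D)$ and $Lv|_D\in H^{t-2s}(D)$, then $v\in H^{s(t)}$.

The operators $L$ and $[L,\chi]$ are of type $s$, with orders $2s$ and $2s-1$. Take $\chi,\chi'\in C_c^\infty(B)$ with $\chi'=1$ near $\operatorname{supp}\chi$. In $D$,
$$L(\chi w)=\chi F+[L,\chi](\chi'w)-\chi L((1-\chi')w),$$
and the last term is smooth. Hence $\chi'w\in H^{s(t)}$ implies $\chi w\in H^{s(t+1)}$. Induction gives the regularity. Continuity follows from the closed graph theorem, applied to $(w,F)\mapsto w/d^s$. ∎

Since $L$ is pseudolocal, the regularity statement also applies to compactly supported distributions that lie in $H^s_{\rm loc}(B)$.

**Lemma 7.** Let $f\in C_c^\infty(\Sigma\setminus K)^{k+1}$.

1. Formula (1) defines a distribution supported in $\overline\Omega$ and of class $H^s$ away from $\operatorname{supp}f$. It holds for all $F\in H^{-s}(\mathbb R^n)$ that are smooth near $\operatorname{supp}f$. Also $(L+P)u_f=0$ in $\Omega$.
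2. For two perturbations, $u_f^{P_1}-u_f^{P_2}\in\widetilde H^s(\Omega)$.
3. If $s<1$, then $u_f\in d_+^{s-1}C^\infty$ near $\Sigma\setminus K$, and $u_f/d^{s-1}=c_sf$ there.

*Proof.* Let $B$ be a small neighbourhood of $\operatorname{supp}f$. By Lemma 6, the right side of (1) is continuous in $F\in H^{-s}(\mathbb R^n)\cap C^\infty(B)$. It vanishes if $F=0$ in $\Omega$. This gives the first two assertions of 1, and $Pu_f$ is defined by cutting $u_f$ off near $\operatorname{supp}f$. The choice $F=(L+P^t)\psi$, with $\psi\in C_c^\infty(\Omega)$, gives the equation.

The difference $w=G_{P_1}^tF-G_{P_2}^tF$ solves $Lw=0$ in $B\cap\Omega$. By Lemma 6, $|\int f\cdot\gamma w|\le C\|F\|_{H^{-s}}$. This proves 2.

For 3, choose a smooth bounded domain $D$ that agrees with $\Omega$ near $\operatorname{supp}f$. By Green's formula [G2], the solution $u_f^D$ of (1) for $D$ and $P=0$ is the solution in $d_+^{s-1}C^\infty$ with trace $c_sf$. The proof of 2 gives $u_f-u_f^D\in H^s$. Apply Lemma 6 to this difference near $\operatorname{supp}f$, and to $u_f$ elsewhere. ∎

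### 2.2 The extension

Put $a=1-2\sigma$ and $X=(x,y)\in\mathbb R^n\times[0,\infty)$. On this half-space, $L^2$ and $H^1$ always carry the weight $y^a$, and $B_\rho$ denotes the intersection of a ball with the half-space.

A solution $U\in H^1_{\rm loc}$ of $\operatorname{div}(y^a\nabla U)=0$ has a trace $U(\cdot,0)\in H^\sigma_{\rm loc}$. It also has a conormal derivative $NU=-\lim_{y\to0}y^a\partial_yU\in H^{-\sigma}_{\rm loc}$.

For a compactly supported distribution $v$, let $Ev$ be its Caffarelli–Silvestre extension [CS]: the convolution of $v$ with $c\,y^{2\sigma}(|x|^2+y^2)^{-n/2-\sigma}$. Then $|Ev|\le Cy^{-M}$ for some $M$ and all $y\le1$. Near any point where $v\in H^\sigma$, we have $Ev\in H^1$ and $NEv=c(-\Delta)^\sigma v$, with $c>0$.

Let $\mathcal O$ be relatively open in the half-space. We call $U\in H^1_{\rm loc}(\mathcal O)$ a *local solution* if
$$\operatorname{div}(y^a\nabla U)=0\ \text{ for }y>0,\qquad U(\cdot,0)=0\ \text{ outside }\Omega,\qquad NU=0\ \text{ in }\Omega .$$
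By density, $\int y^a\nabla U\cdot\nabla\Phi=0$ for every compactly supported $\Phi\in H^1(\mathcal O)$ whose trace vanishes outside $\Omega$. We may always assume that $U$ is real.

Local solutions are real analytic for $y>0$. The even reflections of $U^\pm$ are subsolutions for the $A_2$ weight $|y|^a$. The Caccioppoli and Moser estimates [HKM, Ch. 3] therefore give, for $B_\rho\Subset\mathcal O$ and every $p>0$,
$$\|\nabla U\|_{L^2(B_{\rho-h})}\le \frac Ch\|U\|_{L^2(B_\rho)},\tag{3}$$
$$\sup_{B_{\rho/2}}|U|^p\le C_p\,\frac{\int_{B_\rho}y^a|U|^p}{\int_{B_\rho}y^a}.\tag{4}$$
The constants do not depend on $\Omega$.

Suppose that all derivatives $\partial^\alpha U$ in some set of the $x$-variables are local solutions near $\overline{B_\rho}$. Iterating (3), with $h$ comparable to $\rho/|\alpha|$, gives
$$\|\partial^\alpha U\|_{H^1(B_{\rho/2})}\le C^{|\alpha|+1}|\alpha|!.\tag{5}$$

**Lemma 8.** Let $U$ be a local solution in a set $\mathcal O$ that meets $\partial\Omega\times\{0\}$ only at points of $\Sigma$. Then $U(\cdot,0)\in d_+^\sigma C^\infty$ near these points. The map
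$$U\mapsto\tau U:=\big(U(\cdot,0)/d^\sigma\big)\big|_\Sigma$$
is continuous from local solutions, with the $H^1_{\rm loc}$ topology, to $C^\infty$. Moreover, $\tau U=0$ if and only if every $\partial_{x_i}U$ is a local solution.

*Proof.* Near a point of $\Sigma$, write
$$U=Ev+V,\qquad v=\chi U(\cdot,0),\tag{6}$$
where $\chi$ is a cutoff equal to one near the point. The function $V$ has zero trace there. Difference quotients show that $\partial_x^\alpha V\in H^1_{\rm loc}$ for all $\alpha$, so $NV$ is smooth. Since $c(-\Delta)^\sigma v=-NV$ locally in $\Omega$, Lemma 6 applies with $\sigma$ in place of $s$. Continuity again follows from the closed graph theorem.

If $\tau U=0$, then $\partial_iv\in d_+^\sigma C_c^\infty\subset H^\sigma$. Hence $\partial_iU=E\partial_iv+\partial_iV\in H^1$ near the point. Away from $\partial\Omega\times\{0\}$, the same regularity follows from difference quotients. The three conditions defining a local solution can now be differentiated.

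Conversely, if all $\partial_iU$ are local solutions, then $\nabla_xU(\cdot,0)=O(d^\sigma)$. This forces $\tau U=0$. ∎

## 3. The angular spectrum of a wedge is simple

Let $\mathbb S=\{\omega\in S^2:\omega_3>0\}$, and let $I=\{(\cos\varphi,\sin\varphi,0):|\varphi|<\theta/2\}$. Consider the form $\int_{\mathbb S}\omega_3^a|\nabla\psi|^2$ on functions whose trace vanishes on the equator outside $I$. It defines a self-adjoint operator $\mathcal A\ge0$ in $L^2(\mathbb S,\omega_3^a\,d\omega)$, with compact resolvent.

**Theorem 9.** Let $\theta\in(0,2\pi)\setminus\{\pi\}$. Every eigenvalue of $\mathcal A$ is simple. For every eigenfunction $\psi$, the function $\psi/\operatorname{dist}(\cdot,\partial I)^\sigma$ on $I$ has a nonzero limit at each endpoint.

*Proof.* Fix an eigenvalue $\mu$.

**Step 1: separation of variables.** Put $\lambda=\cos^2(\theta/2)$ and $\lambda'=\sin^2(\theta/2)$. Both are positive. For $(u,v)\in(0,\pi)^2$, set
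$$p=\sqrt{1-\lambda\cos^2u},\qquad\tilde p=\sqrt{1-\lambda'\cos^2v},\qquad\omega=(\tilde p\cos u,\ p\cos v,\ \sin u\sin v).$$
These sphero-conal coordinates map the square diffeomorphically onto $\mathbb S$. The metric becomes
$$(\lambda\sin^2u+\lambda'\sin^2v)\big(p^{-2}du^2+\tilde p^{-2}dv^2\big).$$
If $\theta<\pi$, then $I$ is the side $u=0$. If $\theta>\pi$, then $I$ is the complement of the closed side $u=\pi$.

Let $dm=p^{-1}\sin^au\,du$ and $d\tilde m=\tilde p^{-1}\sin^av\,dv$. The form of $\mathcal A-\mu$ is
$$\iint\Big(p^2\psi_u^2+\tilde p^2\psi_v^2-\mu(\lambda\sin^2u+\lambda'\sin^2v)\psi^2\Big)\,dm\,d\tilde m.$$
Functions in the form domain vanish on $u=\pi$, so they belong to $L^2(m\otimes\tilde m)$ by the one-dimensional Poincaré inequality. This is therefore the form of $T\otimes1+1\otimes\widetilde T$, where
$$TA=-\frac{p}{\sin^au}\big(p\sin^au\,A'\big)'-\mu\lambda\sin^2u\,A,$$
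and $\widetilde T$ is defined in the same way with $v,\tilde p,\lambda'$.

The operator $T$ has the Neumann condition at $0$ and the Dirichlet condition at $\pi$. The operator $\widetilde T$ has Dirichlet conditions at both ends if $\theta<\pi$, and Neumann conditions at both ends if $\theta>\pi$. Since $\sin^{\pm a}$ is integrable, both are regular Sturm–Liouville operators, with simple discrete spectrum.

Consequently $\ker(\mathcal A-\mu)$ is spanned by products $A(u)B(v)$ with
$$TA=hA,\qquad\widetilde TB=-hB,\tag{7}$$
one product for each $h$ for which (7) has nonzero solutions. We must show that there is only one such $h$.

**Step 2: a Fuchsian equation.** Substitute $t=\lambda\sin^2u$ in the first equation of (7), and $t=-\lambda'\sin^2v$ in the second. Both become the Heun equation
$$Y''+\Big(\frac{1-\sigma}{t}+\frac1{2(t-\lambda)}+\frac1{2(t+\lambda')}\Big)Y'+\frac{\mu t+h}{4t(\lambda-t)(t+\lambda')}\,Y=0.\tag{8}$$
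Its exponents are $0,\sigma$ at $t=0$, and $0,\frac12$ at $t=\lambda$ and $t=-\lambda'$. At infinity the growth exponents are the real roots $\kappa_-<\kappa_+$ of $\kappa^2+(1-\sigma)\kappa=\mu/4$. They do not depend on $h$, and
$$\kappa_++\kappa_-=\sigma-1.\tag{9}$$

Take the Frobenius basis $Y=1+O(t)$, $Z=c\,t^\sigma(1+O(t))$ in the upper half-plane. The Neumann condition selects $Y$, and the Dirichlet condition selects $Z$. Let $M_\lambda,M_0,M_{-\lambda'}$ be the monodromy matrices in this basis, for simple loops based in the upper half-plane.

A turn around $\lambda$ corresponds to $u\mapsto\pi-u$. By the boundary conditions on $A$, it takes $Y$ to a multiple of $Z$. Since $M_\lambda^2=1$, we can choose $c\neq0$ so that
$$M_\lambda=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad M_0=\begin{pmatrix}1&0\\0&e^{2\pi i\sigma}\end{pmatrix}.$$

A turn around $-\lambda'$ corresponds to $v\mapsto\pi-v$, under which $B$ is even or odd. Hence $Z$ (if $\theta<\pi$) or $Y$ (if $\theta>\pi$) is an eigenvector of $M_{-\lambda'}$. This matrix is thus triangular, with diagonal $(\varepsilon,-\varepsilon)$, where $\varepsilon=\pm1$, and one off-diagonal entry $b$. The position of $b$ depends only on $\theta$.

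The monodromy $M_\infty$ along a large circle is the product of the three matrices in a fixed order. Its trace is $b$ times a nonzero constant independent of $h$ and $\varepsilon$. The trace also equals $e^{2\pi i\kappa_+}+e^{2\pi i\kappa_-}$. Therefore **$b$ is independent of $h$ and $\varepsilon$**. Note also that $M_\infty$ is not scalar, since otherwise $M_\lambda$ would be triangular.

**Step 3: uniqueness of $h$.** Suppose that $h_1,h_2$ both occur in (7), with bases $(Y_i,Z_i)$ and signs $\varepsilon_i$. Put $\eta=\varepsilon_1\varepsilon_2$, and replace $Z_2$ by $\eta Z_2$. If the first equation has matrices $M_\lambda,M_0,M_{-\lambda'}$, the second now has
$$\eta M_\lambda,\qquad M_0,\qquad\eta M_{-\lambda'}.$$
In particular, the two equations have the same $M_\infty$.

Set $W=Y_1Z_2-Z_1Y_2$. Near $\lambda$ and $-\lambda'$, it is bounded and changes at most by a sign under continuation. Near $0$, it is $t^\sigma$ times a holomorphic function. Hence $(t^{-\sigma}W)^2$ is entire.

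At infinity, each equation has a solution asymptotic to $t^{\kappa_-}$, which is an eigenvector of $M_\infty$ with eigenvalue $e^{2\pi i\kappa_-}$. Since $M_\infty$ is not scalar, this eigenspace is a line. A single constant change of basis, applied to both pairs $(Y_i,Z_i)$, therefore makes both first members $O(|t|^{\kappa_-})$. All solutions are $O(|t|^{\kappa_+})$ for bounded $\arg t$, including when logarithms occur.

By (9), $W=O(|t|^{\sigma-1})$. Liouville's theorem now gives $W=0$, that is, $Z_1/Y_1=Z_2/Y_2$. Differentiate this identity. The two Wronskians are proportional, because the coefficient of $Y'$ in (8) does not depend on $h$. So $Y_1^2$ and $Y_2^2$ are proportional, and hence $Y_1=Y_2$. Subtracting the two equations gives $h_1=h_2$.

**Step 4: the endpoints.** Every eigenfunction is now known to be a product $A(u)B(v)$. If $\theta<\pi$, its trace on $I$ is $A(0)B(v)\sim c\,v^{2\sigma}$ as $v\to0$, with $c\ne0$. The distance to the endpoint is asymptotic to a positive multiple of $v^2$. If $\theta>\pi$, use $A(u)B(0)\sim c(\pi-u)^{2\sigma}$ in the same way. The other endpoint follows by parity. ∎

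## 4. Unique continuation

### 4.1 Straight wedges

Write $(x_1,x_2,y)=r\omega$ with $\omega\in\overline{\mathbb S}$. Each face of $\mathcal W_\theta$ is parametrized by $(r,x'')$.

**Proposition 10.** Let $O\subset(0,\infty)\times\mathbb R^{n-2}$ be open and connected. Let $U$ be a local solution for the domain $\mathcal W_\theta$ in $O\times\overline{\mathbb S}$. If $\tau U$ vanishes on a nonempty open subset of one face, then $U=0$.

Nothing is assumed near the edge $r=0$.

*Proof.* Let $\psi_j$ be an orthonormal eigenbasis of $\mathcal A$, with eigenvalues $\mu_j$. Write $U=\sum_jU_j(r,x'')\psi_j(\omega)$. For $O'\Subset O$,
$$\int_{O'\times\mathbb S}y^a|\nabla U|^2\,dX=\sum_j\int_{O'}\big(r^{2+a}|\nabla U_j|^2+\mu_jr^aU_j^2\big)\,dr\,dx''.$$
So the series is orthogonal and converges in $H^1_{\rm loc}$. Testing with $\phi(r,x'')\psi_j$ gives
$$\mathcal BU_j=\mu_jU_j,\qquad\mathcal B=r^{-a}\operatorname{div}_{r,x''}\big(r^{2+a}\nabla_{r,x''}\big).\tag{10}$$
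Thus each $U_j$ is real analytic, and each $U_j\psi_j$ is a local solution. By Theorem 9, on the chosen face,
$$\tau(U_j\psi_j)=b_jr^{-\sigma}U_j,\qquad b_j\ne0.$$

Choose balls $O_0\Subset O_1\Subset O$ such that $\tau U=0$ on $O_0$. Then, for some $c>0$ independent of $j$,
$$\|\nabla U_j\|_{L^2(O_0)}+(1+\sqrt{\mu_j})\|U_j\|_{L^2(O_0)}\le Ce^{-c\sqrt{\mu_j}}\|U_j\|_{L^2(O_1)}.$$
This is Agmon's estimate. To prove it, test (10) with $\chi^2e^{2c\sqrt{\mu_j}\phi}U_j$ for small $c$. Here $\chi,\phi\in C_c^\infty(O_1)$, with $\phi=1$ on $O_0$ and $\chi=1$ on $\operatorname{supp}\phi$.

It follows that $\sum_j\pm e^{c\sqrt{\mu_j}}U_j\psi_j$ converges in $H^1(O_0\times\mathbb S)$ for every choice of signs. Fix $\zeta\in O_0$, take the signs of the numbers $b_jU_j(\zeta)$, and use the continuity of $\tau$. This gives
$$\sum_je^{c\sqrt{\mu_j}}\,|b_jU_j(\zeta)|<\infty.\tag{11}$$

Continuity of $\tau$ also gives $\sum_jb_jU_j=0$, with convergence in $C^\infty(O_0)$. Applying $\mathcal B^m$, we obtain
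$$\sum_j\mu_j^m\,b_jU_j(\zeta)=0,\qquad m=0,1,2,\dots\tag{12}$$

By (11), the function $\sum_jb_jU_j(\zeta)\cos(t\sqrt{\mu_j})$ is holomorphic in $|\operatorname{Im}t|<c$. By (12), its Taylor series at $0$ vanishes. So it vanishes identically. Multiply it by $\cos(t\sqrt{\mu_i})$ and take the mean over $t\in\mathbb R$. Because the $\mu_j$ are distinct, this yields $b_iU_i(\zeta)=0$.

Hence every $U_i$ vanishes on $O_0$, and by analyticity on $O$. ∎

### 4.2 Polyhedra

**Proposition 11.** Let $\Omega$ be a polyhedron, and let $U$ be a local solution near $\partial\Omega\times\{0\}$. If $\tau U=0$ on a nonempty open subset of $\Sigma$, then $U$ vanishes on a nonempty open set.

*Proof.* Let $\mathcal F$ be a component of $\Sigma$ that meets the given subset. It is an open flat face. Near any point of $\mathcal F$, tangential difference quotients of $U$ are local solutions. By (3), so are all tangential derivatives. Estimate (5) and the continuity of $\tau$ show that $\tau U$ is real analytic on $\mathcal F$. Hence $\tau U=0$ on all of $\mathcal F$.

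The relative boundary of $\mathcal F$ has dimension $n-2$, so it contains a point outside the $(n-3)$-skeleton of a triangulation of $\partial\Omega$. Near that point, $\Omega$ is a straight wedge. Its angle is not $\pi$, since otherwise the point would belong to $\mathcal F$. Apply Proposition 10. ∎

### 4.3 Curved edges

**Proposition 12.** Let $0$ be an edge point, and let $\mathcal E\subset\mathbb R^n\times\{0\}$ be the edge through it. Let $U$ be a local solution in $B_R\setminus\mathcal E$, where $B_R$ is centred at $0$. Suppose that $|U|\le Cy^{-M}$ for some $M\geq0$, and that $\tau U=0$ on both faces. Then $U=0$ near $0$.

*Proof.* We may take $R$ small. Put $\delta(X)=\operatorname{dist}(X,\mathcal E)$. Point values and suprema below are taken in $y>0$.

**Step 1: polynomial growth.** Apply (4) on the ball of radius $\delta(X)/2$ about $X$, with $p$ so small that $pM<1+a$. This gives
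$$|U(X)|\le C\delta(X)^{-M}\quad\text{in }B_{R/2}.\tag{13}$$

**Step 2: a contraction estimate.** Let
$$Q(X)=\{X':|X'-X|<4\delta(X),\ \ \delta(X)/4<\delta(X')<4\delta(X)\}.$$
We claim that for every $\epsilon>0$ there is $\delta_0>0$ such that
$$|U(X)|\le\epsilon\sup_{Q(X)}|U|\qquad\text{if }X\in B_{R/4}\text{ and }\delta(X)\le\delta_0.\tag{14}$$

Suppose that (14) fails along points $X_j$ with $\delta_j=\delta(X_j)\to0$. Let $x_j\in\mathcal E$ be nearest to $X_j$, and set
$$V_j(X)=U(x_j+\delta_jX)\Big/\sup_{Q(X_j)}|U|.$$
After passing to a subsequence and rotating, the rescaled domains converge to a wedge $\mathcal W_{\theta'}$. It is a linear image of $\mathcal W_\theta$, so $\theta'\ne\pi$. The rescaled points $X_j$ converge to a point with $r=1$ and $x''=0$.

Let $O=\{1/2<r<2,\ |x''|<1\}$. For large $j$, we have $|V_j|\le1$ on $O\times\overline{\mathbb S}$. By Lemma 8 and (3), both $V_j$ and $\nabla_xV_j$ are bounded in $H^1_{\rm loc}$ there. A subsequence converges in $L^2_{\rm loc}$ to a function $V$ such that $V$ and all $\partial_{x_i}V$ are local solutions for $\mathcal W_{\theta'}$.

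Lemma 8 gives $\tau V=0$, and Proposition 10 gives $V=0$. By (4), $V_j\to0$ locally uniformly. But $|V_j|>\epsilon$ at the rescaled points $X_j$. This contradiction proves (14).

**Step 3: vanishing to infinite order.** We may assume $\delta_0<R/100$. Let $X\in B_{R/8}$, and choose $m\geq0$ with $4^m\delta(X)\le\delta_0<4^{m+1}\delta(X)$.

Apply (14) $m$ times, moving each time to a point where $|U|$ is at least half the supremum. The total displacement is at most $2\delta_0$. The last point has distance at least $4^{-m}\delta(X)$ from $\mathcal E$. By (13),
$$|U(X)|\le C(2\epsilon)^m\big(4^{-m}\delta(X)\big)^{-M}\le C_\epsilon\,(2\epsilon\,16^M)^m.$$
Since $\epsilon$ is arbitrary, $U=O(\delta^J)$ in $B_{R/8}$ for every $J$.

By (3), on balls of radius comparable to $\delta$, the $L^2$ norms of $\nabla U$ and $\nabla\nabla_xU$ over $\{\delta<\rho\}\cap B_{R/16}$ are also $O(\rho^J)$ for every $J$. Cutting off test functions near $\mathcal E$ shows that $U$ and all $\partial_{x_i}U$ are local solutions in the whole of $B_{R/16}$.

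**Step 4: the frequency function.** The equation gives
$$\partial_y(yU_y)=(1-a)U_y-y\Delta_xU.$$
Hence $yU_y\in H^1_{\rm loc}$. Its trace is zero, because $U_y\in L^2$ and $y^{a-2}$ is not integrable at $0$. So $X\cdot\nabla U\in H^1_{\rm loc}$, with trace vanishing outside $\Omega$.

We may therefore test the equation with radial cutoffs times $U$ and times $X\cdot\nabla U$. Set
$$\mathsf H(\rho)=\int_{|X|=\rho}y^aU^2,\qquad\mathsf D(\rho)=\int_{B_\rho}y^a|\nabla U|^2.$$
We obtain Almgren's identities, as in [CS]:
$$\mathsf D=\int_{|X|=\rho}y^aU\partial_\rho U,\qquad\mathsf H'=\frac{n+a}\rho\,\mathsf H+2\mathsf D,\qquad\mathsf D'=\frac{n-1+a}\rho\,\mathsf D+2\int_{|X|=\rho}y^a(\partial_\rho U)^2.$$
If $U\not\equiv0$, then $\mathsf D$ and $\mathsf H$ are positive. The Cauchy–Schwarz inequality shows that $\rho\mathsf D/\mathsf H$ is nondecreasing. Hence $\rho\mathsf H'/\mathsf H$ is bounded as $\rho\to0$, and $\mathsf H(\rho)\ge c\rho^C$. This contradicts Step 3. ∎

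### 4.4 Nowhere analytic boundaries

We use the following theorem of Koch, Rüland and Shi [KRS, Theorem 1]. Suppose that $\operatorname{div}(y^a\nabla U)=0$ in a half-ball, that $\nabla_xU\in C^{\sigma}$ and $y^a\partial_yU\in C^{1-\sigma}$, and that
$$U\ge0,\qquad NU\ge0,\qquad U\cdot NU=0\qquad\text{on }y=0.\tag{15}$$
Then the free boundary $\partial\{U(\cdot,0)>0\}$ is real analytic near each regular point, meaning a point of frequency $1+\sigma$. At any other free boundary point $x_0$, the frequency is at least $2$, and $U=O(|X-x_0|^2)$ [CSS].

**Proposition 13.** Let $\Gamma\subset\Sigma$ be nonempty, open and nowhere real analytic. Let $U$ be a local solution near $\Gamma\times\{0\}$, with $\tau U=0$ on $\Gamma$. Then $U$ vanishes on a nonempty open set.

*Proof.* Write $U(\cdot,0)=d_+^\sigma b$.

Suppose first that $b$ vanishes to infinite order on $\Gamma$. By Lemma 8, every $\partial_x^\alpha U$ is a local solution. By (5), both $U(\cdot,0)$ and $NU$ are real analytic near a point of $\Gamma$. Each vanishes on one side of $\Gamma$, so both vanish near that point. Weak unique continuation for the extension [Rü, Proposition 2.2] gives $U=0$ there.

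We show that the remaining case is impossible. Let $m\ge1$ be the least integer such that $\partial_d^mb\not\equiv0$ on $\Gamma$. Choose $x_0\in\Gamma$ where this derivative is nonzero, and let $e$ be the inner normal at $x_0$. By Lemma 8, applied repeatedly, $\partial_e^{m-1}U$ is a local solution. Replacing $U$ by $\pm\partial_e^{m-1}U$, we may assume that
$$U(\cdot,0)=d_+^{1+\sigma}b,\qquad b\text{ smooth},\quad b(x_0)>0.\tag{16}$$

We determine the sign of $NU$ from the decomposition (6), using boundary normal coordinates $(x',d)$. The function $v$ is conormal to $\Gamma$. For $\xi\neq0$, the Fourier transforms of $d_+^{1+\sigma}$ and $d_-^{1-\sigma}$ are positive multiples of $(i\xi)^{-2-\sigma}$ and $(-i\xi)^{\sigma-2}$. Also
$$|\xi|^{2\sigma}(i\xi)^{-2-\sigma}=(-i\xi)^{\sigma-2}.$$
The symbol calculus for conormal distributions [Hö, §18.2] therefore gives, near $x_0$,
$$NU=c\,b(x',0)\,d_-^{1-\sigma}+\mathcal R,\qquad c>0.$$
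Modulo smooth functions, $\mathcal R$ has an amplitude of order $\sigma-3<-2$ in $\xi$, so $\mathcal R\in C^1$. Since $NU=0$ in $\Omega$, we have $\mathcal R=0$ for $d>0$. Thus $\mathcal R=O(d_-)$, and $NU\ge0$ near $x_0$. This proves (15).

The required Hölder regularity also follows from (6). The extension of order $\sigma$ preserves $C^\sigma$, and $\nabla v\in C^\sigma$. The function $y^a\partial_yEv$ is a multiple of the extension of order $1-\sigma$ of $(-\Delta)^\sigma v\in C^{1-\sigma}$ [CS]. For $V$, whose $x$-derivatives are all locally bounded, integrate $\partial_y(y^a\partial_yV)=-y^a\Delta_xV$ in $y$.

By (16), the free boundary near $x_0$ is $\Gamma$, and $U$ is not $O(|X-x_0|^2)$. So $x_0$ is a regular point, and $\Gamma$ is analytic near $x_0$. This contradicts the hypothesis. ∎

### 4.5 Proof of Theorem 4

Put $v=(-\Delta)^kw$ and $U=Ev$. Then $v$ vanishes outside $\overline\Omega$. In $\Omega\setminus K$, it is smooth and satisfies $(-\Delta)^\sigma v=0$.

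By Lemma 6 and the hypothesis, $w\in d_+^{s+k+1}C^\infty$ near $\Gamma\cap\Sigma$. Since $s+k+1-2k=\sigma+1$, we have $v\in d_+^{\sigma+1}C^\infty$ there. Hence $U$ is a local solution near $\Gamma\cap\Sigma$, with $\tau U=0$. It is also a local solution away from $(K\cup\partial\Omega)\times\{0\}$, and it satisfies $|U|\le Cy^{-M}$ for $y\le 1$. In case (a) we have $k=0$, and $U$ is a local solution near all of $\partial\Omega\times\{0\}$.

Proposition 11, 12 or 13 now shows that $U$ vanishes on an open set. By analyticity, $U=0$ for $y>0$, so $v=0$. Since $w\in L^2$ and $(-\Delta)^kw=0$, we conclude that $w=0$. ∎

## 5. The inverse problems

### Proof of Theorem 1

By Lemma 7, $w=u_f^{P_1}-u_f^{P_2}$ belongs to $\widetilde H^s(\Omega)$ and solves $Lw=0$ in $\Omega\setminus K$. If $\operatorname{supp}f$ has small enough diameter, then $\Gamma_2\setminus\operatorname{supp}f$ is admissible. Hypothesis (2) and Theorem 4 then give $w=0$. By a partition of unity,
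$$u_f^{P_1}=u_f^{P_2}=:u_f\qquad\text{for all }f\in C_c^\infty(\Gamma_1\cap\Sigma)^{k+1}.$$

Let $\psi\in C_c^\infty(\Omega)$, and put $F=(P_1-P_2)^t\psi$. This is an element of $H^{-s}$ supported in $K$. Since $u_f$ solves both equations,
$$0=\langle u_f,F\rangle=\int_\Sigma f\cdot\gamma(G_{P_1}^tF)\,dS$$
for all such $f$. So $w'=G_{P_1}^tF$ satisfies $\gamma w'=0$ on $\Gamma_1\cap\Sigma$, and $Lw'=0$ in $\Omega\setminus K$. Theorem 4 gives $w'=0$, and hence $F=0$ in $\Omega$.

Thus $\langle(P_1-P_2)\phi,\psi\rangle=0$ for all $\phi,\psi\in C_c^\infty(\Omega)$. For differential operators, take $\phi=x^\alpha$ near $\operatorname{supp}\psi$ and use induction on $|\alpha|$, as in [CMRU]. ∎

### Proof of Theorem 2

As above, $u_f^{q_1}=u_f^{q_2}=:u$. Therefore $(q_1-q_2)u=0$ in $\Omega$. If $q_1\ne q_2$, then $u=0$ on a nonempty open subset of $\Omega$, and $Lu=-q_1u=0$ there. Antilocality gives $u=0$.

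This is impossible. Choose $w=d_+^sb$, with $b$ smooth and supported near $\operatorname{supp}f$, such that $\gamma w=\bar f$. By the mapping property recalled in the proof of Lemma 6, $Lw|_\Omega$ extends to some $F\in C_c^\infty(\mathbb R^n)$. Since $w$ vanishes near $K$, we have $w=G_{q_1}^tF$. Then (1) gives $\langle u,F\rangle=\int|f|^2\neq0$. ∎

### Proof of Theorem 3

Let $\mathcal H$ be the completion, in the norm $\|\nabla U\|_{L^2}$, of the smooth compactly supported functions on the closed half-space whose trace is supported in $\Omega$. By the Poincaré inequality, $\mathcal H\subset H^1_{\rm loc}$. Put
$$\mathfrak e_g(U,V)=c\int y^a\big(g(\nabla_xU,\nabla_xV)+U_yV_y\big)\,dV_g\,dy.$$
For a suitable $c=c(s)>0$, the minimizer $E_gv$ with trace $v\in\widetilde H^s(\Omega)$ satisfies [ST]
$$\mathfrak e_g(E_gv,V)=\big\langle(-\Delta_g)^sv,\,V(\cdot,0)\big\rangle_{dV_g}.$$

Let $\mathcal G_g:\mathcal H^*\to\mathcal H$ be the symmetric solution operator of $\mathfrak e_g$. Applying it to the functional $V\mapsto\int FV(\cdot,0)\,dV_g$ and taking the trace solves the Dirichlet problem $(-\Delta_g)^sw=F$ in $\Omega$.

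For every $\Psi\in\mathcal H^*$, the function
$$Z_\Psi=(\mathcal G_{g_1}-\mathcal G_{g_2})\Psi$$
is a local solution over $\mathbb R^n\setminus K$. Taking one metric to be Euclidean and using Lemmas 6 and 8, we see in particular that $u_f^g$ is well defined.

Let $O$ be the unbounded component of $\mathbb R^n\setminus K$. It contains $\partial\Omega$. Propositions 11–13 and analyticity give:

$$\text{if }\tau Z_\Psi=0\text{ on the smooth part of an admissible set, then }Z_\Psi=0\text{ over }O.\tag{17}$$

Fix $f\in C_c^\infty(\Gamma_1\cap\Sigma)$ with small support. Let $\mathcal N$ be a small neighbourhood of $\operatorname{supp}f\times\{0\}$. By Lemma 8 and (3), the functional $U\mapsto\int f\,\tau U$ on local solutions in $\mathcal N$ is bounded by $C\|U\|_{L^2(\mathcal N)}$. By the Hahn–Banach theorem, it is represented by some $\Phi\in\mathcal H^*$ supported in $\overline{\mathcal N}$ and independent of the metric.

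If $\Psi$ vanishes near $\overline{\mathcal N}$, then
$$\int f\,\tau(\mathcal G_{g_j}\Psi)=\langle\Phi,\mathcal G_{g_j}\Psi\rangle=\langle\Psi,\mathcal G_{g_j}\Phi\rangle.$$
So $u_f^{g_j}$ is the trace of $\mathcal G_{g_j}\Phi$ outside $\overline{\mathcal N}$. The hypothesis gives $\tau Z_\Phi=0$ on $(\Gamma_2\cap\Sigma)\setminus\overline{\mathcal N}$. By (17), $Z_\Phi=0$ over $O$.

Now let $\Psi$ have compact support in $O\times[0,\infty)$. Then
$$\int f\,\tau Z_\Psi=\langle\Phi,Z_\Psi\rangle=\langle\Psi,Z_\Phi\rangle=0.$$
Varying $f$ and applying (17) on $\Gamma_1$, we find that $Z_\Psi=0$ over $O$ for every such $\Psi$.

Choose a smooth open set $D$ with $K\subset D\Subset\Omega$ and connected exterior. This is possible by filling in the bounded complementary components of a smooth neighbourhood of $K$. For $h\in C_c^\infty(\Omega\setminus\overline D)$, let $v_1$ solve $(-\Delta_{g_1})^sv_1=0$ in $D$, with $v_1=h$ outside $D$.

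The functional $\Psi=\mathfrak e_{g_1}(E_{g_1}v_1,\cdot)$ depends only on the trace and is supported in $(\overline\Omega\setminus D)\times\{0\}$. Let $v_2$ be the trace of $\mathcal G_{g_2}\Psi$. Since $Z_\Psi=0$ over $O$, we have $v_2=h$ outside $D$. By construction,
$$(-\Delta_{g_2})^sv_2=0\ \text{ in }D,\qquad(-\Delta_{g_2})^sv_2=(-\Delta_{g_1})^sv_1\ \text{ in }\Omega\setminus\overline D.$$
The exterior Dirichlet-to-Neumann maps of $g_1$ and $g_2$ for $D$ therefore agree on $\Omega\setminus\overline D$.

Finally, we apply [FGKRSU, Theorem 1.1]. It concerns two smooth metrics that are Euclidean outside a compact set and equal outside a smooth bounded open set $D$ with connected exterior. It states that if their partial exterior Dirichlet-to-Neumann maps agree, they are related by a diffeomorphism fixing the exterior of $D$. ∎

## 6. The ball: proof of Proposition 5

Let $\Omega$ be the unit ball, and put $\rho=1-|x|^2$. Riesz's formula for the Green function (see [Ab, Gh]) gives
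$$\gamma(G_0^tF)(z)=c\int_\Omega\frac{\rho(x)^s}{|x-z|^n}\,F(x)\,dx,\qquad F\in C_c^\infty(\Omega),\tag{18}$$
with $c>0$.

Take $F=\rho^{1-s}\Delta\phi$, where $0\ne\phi\in C_c^\infty(\Omega)$ is real. The function $\rho(x)|x-z|^{-n}$ is harmonic in $x$, so $w=G_0^tF$ has $\gamma w=0$ on the whole sphere. Yet $w\ne0$, and $Lw=0$ in $\Omega\setminus\operatorname{supp}\phi$. Thus the conclusion of Theorem 4 fails.

Next let $f\ge0$ be nonzero. By (1) and (18), $u_f^0>0$ in $\Omega$. For small $\epsilon>0$, the function $u=u_f^0+\epsilon w$ is positive on $\operatorname{supp}F$. Then $q=-\epsilon F/u$ is a small nonzero element of $C_c^\infty(\Omega)$, and $(L+q)u=0$ in $\Omega$.

By Lemma 7, $u-u_f^q$ belongs to $\widetilde H^s(\Omega)$. It solves the homogeneous equation, so $u=u_f^q$. Hence $\Lambda_qf=\Lambda_0f$ although $q\ne0$, and the conclusion of Theorem 2 fails. ∎
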